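# Uniqueness of the quenched state of the Gaussian Edwards–Anderson spin glass in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Gaussian Edwards–Anderson model has exactly one translation-invariant quenched state, in every dimension and at every temperature, including zero. Hence the periodic quenched state converges without subsequences, and the translation-covariant ground-state metastate is unique. The specific heat is bounded, so there is never a latent heat. The quenched state consists either of one pair of pure states or of a continuum of equidistant pairs. In two dimensions there is one pair at every temperature, the link overlap is self-averaging, and the variance bound for the periodic–antiperiodic free energy difference is not saturated.

## 1. Setting and results

Let $d\ge2$. The couplings $J=(J_e)$ on the edges of $\mathbb Z^d$ are independent standard Gaussians, with law $\gamma$. For $e=\{x,y\}$ put $\sigma_e=\sigma_x\sigma_y$. The Hamiltonian is $-\sum_eJ_e\sigma_e$, and $\beta\in(0,\infty]$ is fixed.

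Let $\Lambda_n=[-n,n]^d\cap\mathbb Z^d$, and let $\Gamma_n^\tau$ be the Gibbs measure in $\Lambda_n$ with boundary condition $\tau$. At $\beta=\infty$ it is the point mass at the minimizer. An infinite-volume Gibbs measure at $\beta=\infty$ is any probability measure on ground states, the configurations whose energy no finite flip lowers.

Write $\theta_x$ for translations and $B_n$ for the set of edges $\{x,x+\mathbf e_i\}$ with $x\in\Lambda_n$. The link overlap on a finite edge set $B$ is
$$R_B(\sigma,\tau)=|B|^{-1}\sum_{e\in B}\sigma_e\tau_e .$$

A *quenched state* is a law of $(J,\sigma)$ under which $J\sim\gamma$ and the conditional law of $\sigma$ is a Gibbs measure for $J$. It is *stationary* if it is translation invariant. Averaging any translation-covariant metastate gives a stationary quenched state. At $\beta=\infty$ the conditional law of $\pm\sigma$ is the ground-state metastate itself.

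**Theorem 1.** For every $d$ and every $\beta\in(0,\infty]$:

1. There is exactly one stationary quenched state $\nu$. It is weakly mixing. The joint law of couplings and spins on the torus of side $L$ converges locally to $\nu$ as $L\to\infty$.
2. For every bounded Lipschitz local function $f(J,\sigma)$ and every boundary condition $\tau(J)$, depending measurably on $J$ in any way,
$$\frac1{|\Lambda_n|}\sum_{x\in\Lambda_n}\big|\mathbb E\,\Gamma_n^{\tau(J)}(f\circ\theta_x)-\nu(f)\big|\le C(d,\beta,f)\,n^{-1/6}.$$
3. The pressure $p=\lim|\Lambda_n|^{-1}\mathbb E\log Z_{\Lambda_n}$ is differentiable on $(0,\infty)$, and $p'$ is $d$-Lipschitz.

Write $\nu=\gamma(dJ)\rho_J(d\sigma)$. By uniqueness, $\nu$ is invariant under lattice symmetries and under $\sigma\mapsto-\sigma$.

For $\beta<\infty$ let $\alpha=\alpha_{J,\sigma}=\lim_n\Gamma_n^\sigma$. This limit exists $\nu$-a.s., is tail trivial, and is a version of $\rho_J$ conditioned on the tail [G, Ch. 7]. It is the pure state containing $\sigma$. For $\beta=\infty$ let $\alpha=\delta_\sigma$. Let $\bar\alpha$ be the global flip of $\alpha$, and put
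$$m_e(J)=\rho_J(\sigma_e),\qquad q=\mathbb E\,m_e^2,\qquad b_e=\alpha(\sigma_e)-m_e,\qquad s=\mathbb E\,b_e^2 .$$

**Theorem 2.** For every $d$ and $\beta\in(0,\infty]$, two independent samples $\sigma,\sigma'$ from $\rho_J$ satisfy $R_{B_n}(\sigma,\sigma')\to q$ almost surely. Exactly one of the following holds.

* **(A)** $s=0$, and $\rho_J=\frac12(\alpha+\bar\alpha)$ almost surely.
* **(B)** $s>0$, and the pure states of two independent samples satisfy $|B_n|^{-1}\sum_{e\in B_n}(\alpha(\sigma_e)-\alpha'(\sigma_e))^2\to2s$ almost surely. In particular, the pure-state decomposition of $\rho_J$ has no atoms.

**Theorem 3.** For $d=2$, alternative (A) holds at every $\beta\in(0,\infty]$.

**Corollary 4.** Suppose (A) holds, as it does for $d=2$. Let $f$ be a local spin function with $f(-\sigma)=f(\sigma)$.

1. The periodic Gibbs expectation of $f$ converges in probability to $\rho_J(f)$. Moreover,
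$$\mathbb E\max_\tau\frac1{|\Lambda_n|}\sum_{x\in\Lambda_n}\big|\Gamma_n^\tau(f\circ\theta_x)-\rho_J(f\circ\theta_x)\big|\to0 .$$
2. The link overlap of two replicas on the torus converges to $q$ in $L^2$.
3. The periodic–antiperiodic free energy difference $X_L$ (the ground-state energy difference if $\beta=\infty$) satisfies $\operatorname{Var}X_L=o(L^{d-1})$.

### Previous work and what is new

Contucci, Giardinà and Giberti [CGG] derive overlap identities from variance bounds such as the Aizenman–Fisher bound $\operatorname{Var}X_L=O(L^{d-1})$. They note that this bound is not expected to be saturated. Their identities, like those of [CG], hold after averaging over a parameter or for almost every $\beta$. The aim of such identities is to determine the structure of the quenched state.

Metastates were introduced by Aizenman and Wehr [AW] and by Newman and Stein; see the review [NRS]. They are constructed along subsequences. The rounding theorem of [AW] excludes first-order transitions for $d\le2$. Newman and Stein [NS1] proved that two distinct planar ground-state pairs from periodic metastates differ along a single path. Uniqueness results in the half-plane are in [ADNS, AD].

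Volume-order lower bounds on the variance of free energy differences between incongruent states were proved under a hypothesis in [ANSW]. Newman and Stein give such bounds within a periodic metastate at positive temperature [NS2] and at zero temperature [NS3]. That approach is used to exclude incongruent states from a planar periodic metastate, and we claim no priority for this consequence of Theorem 3. Our proofs do not use [ANSW, NS2, NS3].

The main new results are Theorems 1 and 2. For $d\ge3$ and low temperature we know of no earlier proof of uniqueness or convergence of the quenched state, or of the absence of latent heat. A constant overlap in the metastate-averaged state was predicted by Read [R]. To our knowledge, the uniformity over coupling-dependent boundary conditions and the bound $o(L)$ in Corollary 4 are also new.

We do not decide between (A) and (B) for $d\ge3$, or whether $\alpha=\bar\alpha$ in the plane at positive temperature. Nor do we exclude exceptional non-stationary states that differ from $\rho_J$ on a set of density zero.

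## 2. Log-concavity and the proof of Theorem 1

The gauged coupling law below is the Gaussian form of a distribution studied by Nishimori [N]. Our starting point is that it is strongly log-concave.

**Lemma 5.** On a finite graph with $\beta<\infty$, sample $J$ and then sample $\sigma$ from the Gibbs measure. Put $K_e=J_e\sigma_e$. Then $\sigma$ is uniform and independent of $K$, and $K$ has density $e^{-|K|^2/2-U(K)}$ with $U$ convex.

*Proof.* For fixed $\sigma$, the map $J\mapsto K$ preserves Gaussian measure, and $Z(J)=Z(K)$ by gauge invariance. The density of $(K,\sigma)$ is therefore proportional to
$$\exp\Big(-\tfrac12|K|^2+\beta\sum_eK_e-\log Z(K)\Big).$$
This does not depend on $\sigma$, and $\log Z$ is convex. ∎

By the Brascamp–Lieb and Bakry–Émery inequalities [BGL], every 1-Lipschitz function $\varphi(K)$ satisfies, uniformly in $\beta$,
$$\operatorname{Var}\varphi\le1,\qquad \mathbb E e^{\lambda(\varphi-\mathbb E\varphi)}\le e^{\lambda^2/2}.\tag{1}$$
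In particular, on a graph with edge set $E$,
$$0\le\partial_\beta^2\,\mathbb E\log Z\le\operatorname{Var}\Big(\sum_eK_e\Big)\le|E| .\tag{2}$$
So $p$ is convex and $p-d\beta^2/2$ is concave. This proves part 3.

*Remark.* Gaussian integration by parts turns (2) into the Ghirlanda–Guerra identity at every $\beta$, with a rate. For a function $|h|\le1$ of $k$ replicas,
$$\Big|k\,\mathbb E\langle hR_{1,k+1}\rangle-\mathbb E\langle h\rangle\,\mathbb E\langle R_{1,2}\rangle-\sum_{l=2}^k\mathbb E\langle hR_{1,l}\rangle\Big|\le\frac1{\beta\sqrt{|E|}} .$$

Let $\mu_n$ be the joint law of $J$ and the spins in $\Lambda_n$, with free boundary conditions at inverse temperature $\beta'$. Here $\beta'=\beta$ if $\beta<\infty$, and $\beta'=n^{2/3}$ otherwise. Set the spins outside $\Lambda_n$ to $+1$. Put $N=|\Lambda_n|$.

**Lemma 6.** Let $P$ be a law of $(J,\sigma)$ with $J\sim\gamma$ such that, given $J$, the law of the spins in $\Lambda_n$ is a mixture of the $\Gamma_n^\tau$. Let $g$ be a bounded probability density with respect to $P$, and let $f$ be bounded, Lipschitz and local. Then
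$$\frac1N\sum_{x\in\Lambda_n}\big|P(g\cdot f\circ\theta_x)-\mu_n(f\circ\theta_x)\big|\le C(d,\beta,f,\|g\|_\infty)\,n^{-1/6}.$$

*Proof.* We first find $Y(J)\ge0$ such that
$$P(\sigma_{\Lambda_n}\mid J)\le e^{Y}\mu_n(\sigma_{\Lambda_n}\mid J),\qquad \mathbb EY\le CNn^{-1/3}.\tag{3}$$
Let $D$ be the sum of $|J_e|$ over the edges leaving $\Lambda_n$. For $\beta<\infty$, take $Y=2\beta D$.

For $\beta=\infty$, the energy inside $\Lambda_n$ is $P$-a.s. within $2D$ of its minimum. Hence $\mu_n(\sigma_{\Lambda_n}\mid J)\ge e^{-2\beta'D-\mathcal S}$, where $\mathcal S$ is the entropy of $\mu_n(\cdot\mid J)$. Take $Y=2\beta'D+\mathcal S$. One spin and the bond variables determine the configuration, so
$$\mathcal S\le\log2+C\sum_e(1-\langle\sigma_e\rangle^2)^{1/2}.$$
Integration by parts gives $\beta'\,\mathbb E(1-\langle\sigma_e\rangle^2)=\mathbb E J_e\langle\sigma_e\rangle\le1$. This proves (3).

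By (3), the law of $(J,\sigma_{\Lambda_n})$ under $gP$ has relative entropy at most
$$\log\|g\|_\infty+\|g\|_\infty\mathbb EY\le CNn^{-1/3}$$
with respect to $\mu_n$.

Discard the $O(N/n)$ translates of $f$ not supported in $\Lambda_n$. Let $S=\sum_x\pm f\circ\theta_x$ over the others, with arbitrary deterministic signs, and view $S$ as a function of $(K,\sigma)$. It is $C\sqrt N$-Lipschitz in $K$. Changing one spin at fixed $K$ changes it by at most $C$. Lemma 5, (1) and the bounded differences inequality give
$$\log\mu_n\big(e^{\lambda(S-\mu_nS)}\big)\le C\lambda^2N .$$
The entropy inequality now yields $\lambda\,(P(gS)-\mu_nS)\le CNn^{-1/3}+C\lambda^2N$. Take $\lambda=n^{-1/6}$ and optimize the signs. ∎

*Proof of parts 1 and 2.* Every subsequential limit of the torus laws is a stationary quenched state. Indeed, the Gibbs kernels are continuous in $J$, and the ground-state condition is closed.

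Apply Lemma 6 with $g=1$ to two stationary quenched states and let $n\to\infty$. They agree on every $f$, which gives uniqueness and convergence. Comparing $\nu$ with $\gamma(dJ)\Gamma_n^{\tau(J)}$ gives part 2. Comparing $g\nu$ with $\nu$ gives
$$N^{-1}\sum_{x\in\Lambda_n}|\nu(g\cdot f\circ\theta_x)-\nu(f)|\to0 .$$
By linearity and density, this is weak mixing. ∎

In particular, $\nu\otimes\nu$ and $\nu\otimes\gamma$ are ergodic.

## 3. Proof of Theorem 2

We show that any fluctuation of the overlap would survive a small rotation of the disorder along the interpolation circle of [CGG]. Finitely many small rotations lead to independent disorder, and this will contradict the ergodicity of $\nu\otimes\nu$.

### 3.1 The overlap is insensitive to finitely many couplings

Insensitivity of overlaps to local changes is also a theme of [NS2, NS3]. We prove the form we need.

**Lemma 7.** Let $W$ be a finite edge set and $\sigma_W=(\sigma_e)_{e\in W}$. The $\nu$-law of $(J,\sigma_W)$ can be realized together with a random function $u:\{\pm1\}^W\to[-\infty,0]$, with $\max u=0$, such that:

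* $(u,J_{W^c})$ is independent of $J_W$;
* given $(J,u)$, the probability that $\sigma_W=\eta$ is proportional to $e^{\beta(u(\eta)+J_W\cdot\eta)}$. At $\beta=\infty$, $\sigma_W$ is the a.s. unique maximizer of $u(\eta)+J_W\cdot\eta$.

*Proof.* On a torus, take
$$u(\eta)=\beta^{-1}\log\sum_{\sigma:\sigma_W=\eta}\exp\Big(\beta\sum_{e\notin W}J_e\sigma_e\Big),$$
or the corresponding maximum if $\beta=\infty$, and subtract $\max u$. The space of such $u$ is compact, so we may pass to a subsequential limit in law. Independence is preserved. The stated conditional probabilities are continuous in $(J_W,u)$, except at ties when $\beta=\infty$. Ties have probability zero by independence. ∎

Put $m^u(J_W)=\mathbb E[\sigma_W\mid J,u]$. Then $m_e=\mathbb E[m^u_e\mid J]$, and this average uses a law of $u$ that does not depend on $J_W$. Two further properties hold, almost everywhere if $\beta=\infty$.

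* **(P1)** $m^u$ is the gradient of a convex function of $J_W$, and $|m_e^u|\le1$.
* **(P2)** When only $J_f$ is increased, $|\Delta m^u_e|\le\Delta m^u_f$.

For (P1), the function is the free energy. For (P2), only the relative weight of the events $\eta_f=\pm1$ changes. The same bound therefore holds for the expectation of any observable bounded by 1.

Let $\operatorname{osc}_fm_e$ be the essential oscillation of $m_e$ as $J_f$ varies, with the other couplings fixed.

**Lemma 8.** As $W=B_n$ grows, $\varepsilon_W:=|W|^{-2}\sum_{e,f\in W}\mathbb E\operatorname{osc}_fm_e\to0$.

*Proof.* By stationarity it suffices to fix $f$ and let $e\to\infty$. Let $\mathbb E_f$ integrate over $J_f$ alone. Each $m_e$ is a translate of one of $d$ bounded functions, and these can be approximated in $L^1(\gamma)$ by local functions. Hence $\mathbb E|m_e-\mathbb E_fm_e|\to0$.

Averaging (P2) gives $|\Delta m_e|\le\Delta m_f$. Fix the other couplings, and partition the $J_f$-axis into finitely many sets on which $m_f$ varies by at most $\epsilon$. Let $c>0$ be the smallest nonzero Gaussian measure of these sets. It does not depend on $e$, and
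$$\operatorname{osc}_fm_e\le2\epsilon+2c^{-1}\mathbb E_f|m_e-\mathbb E_fm_e| .$$
So the bounded variable $\operatorname{osc}_fm_e$ tends to zero in probability. ∎

Take $u,u'$ conditionally independent given $J$, and sample $\sigma_W,\sigma'_W$ from them independently. Given $J$, these are the bond variables of two independent samples from $\rho_J$.

**Lemma 9.** Fix a finite edge set $B$, and let $\mathcal G$ be the sigma-field generated by $(u,u',J_{B^c})$. Then $\mathbb E\operatorname{Var}(R_W(\sigma,\sigma')\mid\mathcal G)\to0$ as $W=B_n$ grows.

*Proof.* First let $\beta<\infty$. The matrix $H^u=\nabla m^u$ is positive semidefinite. Suppose $a_{ef}(J,u')$ satisfies $|a_{ef}|\le1$ and $\int|\partial_fa_{ef}|\,dJ_f\le4$. We claim that
$$|W|^{-2}\Big|\sum_{e,f\in W}\mathbb E[H^u_{ef}a_{ef}]\Big|\le C\varepsilon_W .\tag{4}$$
Indeed, $\mathbb E[H^u_{ef}\mid J,u']=\partial_fm_e$. With $\phi$ the Gaussian density, integration by parts gives
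$$\Big|\int(\partial_fm_e)\,a_{ef}\,\phi\,dJ_f\Big|\le\operatorname{osc}_fm_e\int|\partial_f(a_{ef}\phi)|\,dJ_f\le C\operatorname{osc}_fm_e .$$

Let $r=|W|^{-1}m^u\cdot m^{u'}$. By (P2), (4) applies to $a_{ef}=m^{u'}_em^{u'}_f$. For $g\in W$, positive semidefiniteness gives
$$|(H^um^{u'})_g|^2\le H^u_{gg}\;(m^{u'}\cdot H^um^{u'}),$$
and $\mathbb EH^u_{gg}=\mathbb EJ_gm_g^u\le1$. By Cauchy–Schwarz and the symmetry between $u$ and $u'$, we get $\mathbb E|\partial_gr|\le C\sqrt{\varepsilon_W}$. The Gaussian $L^1$ Poincaré inequality in $J_B$ gives
$$\mathbb E\big|r-\mathbb E[r\mid\mathcal G]\big|\le C|B|\sqrt{\varepsilon_W}.\tag{5}$$

Given $(J,u)$, the covariance matrix of $\sigma_W$ is $H^u/\beta$. Apply the Efron–Stein inequality to the pair $(\sigma,\sigma')$, and then (4) with $a_{ef}=\mathbb E[\sigma'_e\sigma'_f\mid J,u']$. This gives $\mathbb E(R_W-r)^2\le C\varepsilon_W/\beta$. Together with (5), it proves the lemma for $\beta<\infty$.

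For $\beta=\infty$ we have $R_W=r$. Smooth $m^u$ and $m^{u'}$ by the Ornstein–Uhlenbeck semigroup in $J_W$. This preserves (P1) and (P2), commutes with averaging over $u$, and does not increase $\varepsilon_W$. So (5) holds for the smoothed functions, with an absolute constant $C$. Let the smoothing time tend to zero. ∎

### 3.2 Small rotations

Let $\tilde J$ be an independent copy of $J$, and put $J^t=J\cos t+\tilde J\sin t$. Given $(J,\tilde J)$, sample $\sigma\sim\rho_J$ and $\tau\sim\rho_{J^t}$ independently. By the ergodic theorem, $R(t)=\lim_nR_{B_n}(\sigma,\tau)$ exists a.s. Put $q(t)=\mathbb E\,m_e(J)m_e(J^t)$. Then $|q(t)|\le q$, and $q(t)\to q$ as $t\to0$.

**Lemma 10.** For $0\le t\le\pi/2$, $\;\mathbb ER(t)^2\ge\mathbb ER(0)^2-2(q-q(t))$.

*Proof.* We use a known consequence of convexity (cf. [H]). If $F,F'$ are convex Lipschitz functions of finitely many couplings, then
$$\mathbb E\,\nabla F(J)\cdot\nabla F'(J^t)\le\mathbb E\,\nabla F(J)\cdot\nabla F'(J).\tag{6}$$
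For smooth functions, the derivative of the left side with respect to $\cos t$ is $\mathbb E\operatorname{tr}(\nabla^2F(J)\nabla^2F'(J^t))\ge0$. The general case follows by mollification.

Fix $B=B_n$. Let $J^{t,B}$ equal $J^t$ on $B$ and $J$ elsewhere. In the setting of Lemma 9, sample a further configuration $\hat\tau$ from $(J^{t,B},u')$. Given $(J,\tilde J)$, the bond variables of $(\sigma,\hat\tau)$ have law $\rho_J\otimes\rho_{J^{t,B}}$. Put
$$k_0=\mathbb E[R_B(\sigma,\sigma')\mid\mathcal G],\qquad k_t=\mathbb E[R_B(\sigma,\hat\tau)\mid\mathcal G].$$
By (P1) and (6) in the variables $J_B$, we have $k_t\le k_0$. Both lie in $[-1,1]$, so
$$\mathbb ER_B(\sigma,\hat\tau)^2\ge\mathbb Ek_t^2\ge\mathbb Ek_0^2-2\big(q-\mathbb ER_B(\sigma,\hat\tau)\big).$$
Lemma 9 gives
$$\limsup_W\|R_B(\sigma,\sigma')-k_0\|_2\le\|R_B(\sigma,\sigma')-R(0)\|_2,$$
and the right side vanishes as $n\to\infty$. Local approximation of $m_e$ gives $\mathbb ER_B(\sigma,\hat\tau)\to q(t)$. Therefore
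$$\liminf_n\mathbb ER_{B_n}(\sigma,\hat\tau)^2\ge\mathbb ER(0)^2-2(q-q(t)).$$

Now fix $\ell$. Up to an error $o(1)$, $R_{B_n}$ is an average of translates of $R_{B_\ell}$ lying deep inside $B_n$. For these translates, local approximation of $J\mapsto\rho_J(\sigma_e\sigma_f)$ lets us replace $J^{t,B}$ by $J^t$ in the second moment. Jensen's inequality gives
$$\limsup_n\mathbb ER_{B_n}(\sigma,\hat\tau)^2\le\mathbb ER_{B_\ell}(\sigma,\tau)^2.$$
Let $\ell\to\infty$. ∎

Define the centered overlap
$$Q(t)=\lim_n|B_n|^{-1}\sum_{e\in B_n}(\sigma_e-m_e(J))(\tau_e-m_e(J^t)).$$
Expanding the product and using the ergodicity of $\nu\otimes\gamma$ gives $Q(t)=R(t)-q(t)$. Since $\mathbb EQ(t)=0$ and $q(t)^2\le q^2$, Lemma 10 implies
$$\mathbb EQ(0)^2-\mathbb EQ(t)^2\le2(q-q(t)).\tag{7}$$

### 3.3 A quarter turn

Let $\mathcal H_t=L^2(\rho_{J^t})$, and define $\Phi_t:\mathbb R^{B_n}\to\mathcal H_t$ by
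$$\Phi_ta=|B_n|^{-1/2}\sum_{e\in B_n}a_e(\sigma_e-m_e(J^t)).$$
Its Hilbert–Schmidt norm is at most 1. Almost surely, $\Phi_t\Phi_{t'}^*$ converges in Hilbert–Schmidt norm to the operator $T_{t,t'}$ whose kernel is the limiting centered overlap. Singular values of these operators are translation-invariant functions of $(J,\tilde J)$, so they are deterministic.

Put $M_t=\Phi_t^*\Phi_t$. Then
$$\|M_t-M_0\|_{HS}^2=\|\Phi_t\Phi_t^*\|_{HS}^2+\|\Phi_0\Phi_0^*\|_{HS}^2-2\|\Phi_t\Phi_0^*\|_{HS}^2.$$
By (7), the limit is at most $\epsilon_t^2$, where $\epsilon_t=2\sqrt{q-q(t)}$. Taking limits of $\Phi_0(M_t-M_0)\Phi_0^*$ and $\Phi_t(M_t-M_0)\Phi_0^*$ gives
$$\|T_{0,t}T_{t,0}-T_{0,0}^2\|\le\epsilon_t,\qquad\|T_{t,t}T_{t,0}-T_{t,0}T_{0,0}\|\le\epsilon_t.\tag{8}$$

Suppose $T_{0,0}\ne0$. It is positive and compact. Let $\lambda>0$ be its top eigenvalue, and $g>0$ the distance from $\lambda$ to zero and the rest of the spectrum. Let $\Pi_t$ project onto the $\lambda$-eigenspace of $T_{t,t}$. If $\varphi$ is a unit vector in the range of $\Pi_0$, then (8) gives
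$$\|T_{t,0}\varphi\|^2\ge\lambda^2-\epsilon_t,\qquad\|(1-\Pi_t)T_{t,0}\varphi\|\le\epsilon_t/g.$$
So for $t=\pi/(2k)$ with $k$ large, $\Pi_tT_{t,0}$ is a.s. injective on the range of $\Pi_0$. By rotation invariance of $(J,\tilde J)$, the same holds at each later step. Hence
$$\Pi_{kt}T_{kt,(k-1)t}\cdots\Pi_{2t}T_{2t,t}\,\Pi_tT_{t,0}\,\Pi_0:\mathcal H_0\to\mathcal H_{\pi/2}$$
is a.s. nonzero. Its Hilbert–Schmidt norm is at most 1. It annihilates constants, because $T_{0,0}1=0$.

Since $J^{\pi/2}=\tilde J$, the kernel of this operator is a nonzero, translation-invariant, mean-zero element of $L^2(\nu\otimes\nu)$. This contradicts ergodicity.

Thus $Q(0)=0$, that is, $R(0)=q$ almost surely. Equivalently, $\|\Phi_0\|\to0$. So for a.e. $J$ and every $\psi\in L^2(\rho_J)$,
$$|B_n|^{-1}\sum_{e\in B_n}\rho_J\big(\psi\,(\sigma_e-m_e)\big)^2\to0.\tag{9}$$

### 3.4 The dichotomy

By ergodicity of $\nu$,
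$$|B_n|^{-1}\sum_{e\in B_n}b_e^2\to s\quad\text{a.s.}\tag{10}$$
The spatial average of $b_eb'_e$ is the conditional expectation of the centered overlap given $(J,\alpha,\alpha')$. Its limit is therefore zero. This proves (B) when $s>0$.

Suppose $s=0$. At $\beta=\infty$, every $\sigma_e$ is a function of $J$, which is (A). Let $\beta<\infty$, and let $\Delta$ be a finitely supported change of the couplings. Comparing weights on the torus and passing to the limit gives, for $\varphi\ge0$,
$$\nu\big(\varphi(J+\Delta,\sigma)\big)\le e^{2\beta\|\Delta\|_1}\,\nu\big(\varphi(J,\sigma)\,e^{\Delta\cdot J-|\Delta|^2/2}\big).$$
So, $\nu$-a.s., $\alpha_{J+\Delta,\sigma}(\sigma_e)=m_e(J+\Delta)$ for all rational $\Delta$ and all $e$.

The state $\alpha_{J+\Delta,\sigma}$ is the tilt of $\alpha_{J,\sigma}$ by $\exp(\beta\sum_e\Delta_e\sigma_e)$. Hence the gradient of the smooth function
$$\Delta\mapsto\log\alpha_{J,\sigma}\Big(\exp\Big(\beta\sum_e\Delta_e\sigma_e\Big)\Big)$$
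is determined by $J$. The function vanishes at zero, so it is itself determined by $J$. It determines the law of the bond variables under $\alpha$. Thus $\frac12(\alpha+\bar\alpha)$ is a function of $J$, and it equals its mean $\rho_J$. ∎

## 4. The plane at positive temperature

Let $d=2$ and $\beta<\infty$. For a finite edge set $F$, consider the subspace of $L^2(\rho_J)$
$$\mathcal V(F)=\{\sigma\mapsto\alpha_{J,\sigma}(\varphi):\ \varphi\text{ a function of the bond variables in }F\}.$$
The next two lemmas together force $s=0$.

**Lemma 11.** If $s>0$, then for a.e. $J$ and every $r$ there is a set $F$ of $r$ edges with $\dim\mathcal V(F)\ge(1+s/18)^r$.

*Proof.* Let $f_j=\alpha(\varphi_j)$, $1\le j\le D$, be an orthonormal basis of $\mathcal V(F)$, and let $\Pi$ project onto this space. Define $L_e:\mathcal V(F)\to\mathcal V(F\cup\{e\})\ominus\mathcal V(F)$ by
$$L_ef_j=(1-\Pi)\,\alpha\big(\varphi_j(\sigma_e-m_e)\big).$$
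By tail triviality of $\alpha$, as $e\to\infty$ this operator differs by $o(1)$ from $f\mapsto(1-\Pi)(fb_e)$. The latter has norm at most 2, and its squared Hilbert–Schmidt norm is
$$\sum_j\rho_J(f_j^2b_e^2)-\sum_{j,l}\rho_J\big(f_jf_l(\sigma_e-m_e)\big)^2.$$
By (9) and (10), the average of this over $e\in B_n$ tends to $sD$. So some $e$ has $\|L_e\|\le3$ and $\|L_e\|_{HS}^2\ge sD/2$. Its rank is at least $sD/18$. Iterate, starting from $F=\emptyset$. ∎

**Lemma 12.** For a.e. $J$, every set $F$ of $r\ge1$ edges has $\dim\mathcal V(F)\le2r^2$.

*Proof.* We show that the inverse Kasteleyn matrices of two pure states differ by rank at most two.

*Step 1: dimers.* We use Fisher's representation [F]. Add the diagonals $\{x,x+(1,1)\}$ with coupling zero, giving the triangular lattice. Replace each vertex of its hexagonal dual by a small triangle. Give the three new edges weight 1, and give the *long* edge dual to $e$ weight $e^{2\beta J_e}$.

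A configuration $\sigma$ determines the perfect matching $M(\sigma)$ whose long edges are those with $\sigma_e=1$. The components of $M(\sigma)\triangle M(\sigma')$ are cycles and bi-infinite paths. They trace the interfaces of the site configuration $\sigma\sigma'$.

Let $V_n$ be the vertex set of the small triangles dual to faces having a vertex in $\Lambda_n$. Let $O\subset V_n$ be the set of vertices that $M(\sigma)$ matches outside $V_n$. It depends only on the spins outside $\Lambda_n$, and $\Gamma_n^\sigma$ is the dimer measure on $V_n\setminus O$. Write $Z(O)$ for its partition function.

Fix a Kasteleyn orientation of the infinite graph, with antisymmetric weighted adjacency matrix $A$. Let $G$ be the inverse of $A$ restricted to $V_n\setminus O$. The matchings in question extend to the whole plane, so their alternating cycles enclose evenly many vertices. Kasteleyn's theorem [K] and the minor formula for Pfaffians give $Z(O)=|\operatorname{Pf}A_{V_n\setminus O}|$ and
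$$\Gamma_n^\sigma(\sigma_e=1\ \forall e\in F)=c_F\operatorname{Pf}G_{X(F)},\qquad|G_{ab}|\le\frac{Z(O\cup\{a,b\})}{Z(O)}.\tag{11}$$
Here $X(F)$ is the set of endpoints of the long edges dual to $F$, and $c_F$ depends only on $F$ and $J$.

*Step 2: local repair.* Fix $\ell$, and let $n$ be large. Suppose a matching covers $V_n\setminus O$ except for an even set $I\subset V_\ell$. Then it can be changed inside $V_\ell$ into a perfect matching of $V_n\setminus O$. Indeed, it suffices to choose the internal long edges so that each small triangle meets an odd number of chosen long edges. The triangles of $V_\ell$ form a connected graph, so the only obstruction is total parity, which is correct because $|I|$ is even.

The repair is boundedly many-to-one and changes weights by a bounded factor, with bounds depending only on $\ell$ and $J$. In particular, each $G_{ab}$ is bounded uniformly in $n$ and $\sigma$.

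*Step 3: four arms are unlikely.* Let $\sigma,\sigma'$ be independent samples from $\rho_J$. Averaged over $J$, the site process $\sigma\sigma'$ is stationary and has finite energy. By the Burton–Keane theorem [BK], it has at most one infinite cluster of each sign on the triangular lattice. Two disjoint bi-infinite interfaces would produce at least three infinite clusters. So there is at most one such interface.

Let $\mathcal A_n$ be the event that $M(\sigma)\triangle M(\sigma')$ contains four disjoint paths from $V_\ell$ to the boundary of $V_n$. These events decrease, and their intersection requires two bi-infinite interfaces. Hence $\mathbb P(\mathcal A_n\mid J)\to0$ for a.e. $J$.

*Step 4: a cancellation.* Let $G,G'$ correspond to $\sigma,\sigma'$. For distinct $a,b,c,d\in V_\ell$, we claim
$$|\operatorname{Pf}(G-G')_{abcd}|\le C(\ell,J)\,(\Gamma_n^\sigma\otimes\Gamma_n^{\sigma'})(\mathcal A_n).\tag{12}$$
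Introduce Grassmann variables $\psi_x,\psi'_x$ for $x\in V_n$. Put $\chi_x=\psi_x+i\psi'_x$ and $h_{xy}=\psi_x\psi_y+\psi'_x\psi'_y$. The two-point function of $\chi$ is $\pm(G-G')$, so Wick's formula gives
$$\operatorname{Pf}(G-G')_{abcd}=\frac{\pm1}{Z(O)Z(O')}\int\prod_{x\in O}\psi_x\prod_{x\in O'}\psi'_x\;\chi_a\chi_b\chi_c\chi_d\,\exp\Big(\sum_{\{x,y\}}A_{xy}h_{xy}\Big).$$
Expand the exponential in the commuting elements $h_{xy}$. In a contributing multigraph, each of $a,b,c,d$ is the endpoint of a path. That path ends at another of these four points or in $O\triangle O'$.

Suppose a path joins $a$ to $b$. Its factor $\chi_a(\prod h_{xy})\chi_b$ has top degree in the variables on the path. It is therefore invariant under a simultaneous rotation of all pairs $(\psi_x,\psi'_x)$. But rotation by $\vartheta$ fixes each $h_{xy}$ and multiplies $\chi_a\chi_b$ by $e^{2i\vartheta}$. So this factor is zero.

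Only multigraphs with four disjoint paths to the boundary remain. Expand these into monomials and take absolute values. The result is the total weight of pairs of perfect matchings of $V_n\setminus(O\cup I)$ and $V_n\setminus(O'\cup I')$ having four such paths, where $I,I'$ partition $\{a,b,c,d\}$ into even sets. Repair both matchings as in Step 2. The parts of the paths after their last visits to $V_\ell$ are unchanged. This proves (12).

*Step 5: counting dimensions.* Fix a typical $J$ and independent samples $\sigma^0,\sigma^1,\dots$ from $\rho_J$. By Steps 2–4 and a diagonal argument, there is a.s. a subsequence of $n$ along which all the matrices converge entrywise, to limits $G^i$, with all principal $4\times4$ Pfaffians of $D^i=G^i-G^0$ equal to zero. Expansion along a row shows that all larger principal Pfaffians vanish too. Therefore
$$\operatorname{Pf}(G^0+D^i)_X=\sum_{I\subset X,\ |I|\in\{0,2\}}\pm\operatorname{Pf}D^i_I\,\operatorname{Pf}G^0_{X\setminus I}.$$
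By (11), for every $f\in\mathcal V(F)$ the sequence $(f(\sigma^i))_i$ lies in the span of the constant sequence and the sequences $(D^i_{ab})_i$ with $a,b\in X(F)$. Linearly independent functions a.s. remain independent on an infinite i.i.d. sample. Hence
$$\dim\mathcal V(F)\le1+\binom{2r}2\le2r^2 .\qquad∎$$

This proves Theorem 3 for $\beta<\infty$.

## 5. The plane at zero temperature

We use two published results.

* **Newman–Stein [NS1].** For Gaussian couplings on $\mathbb Z^2$, two independent samples from a periodic ground-state metastate a.s. either agree up to a global flip, or their bond variables differ exactly along one bi-infinite self-avoiding dual path.
* **Edmonds–Johnson [EJ].** Let a finite connected graph have weights $w\ge0$ and an even vertex set $T$. The least weight of an edge set whose odd-degree vertices are exactly $T$ equals the minimum of $w\cdot y$ over $y\ge0$ satisfying $y(\delta U)\ge1$ whenever $|U\cap T|$ is odd.

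Here $\delta U$ is the edge boundary of $U$, and $y(F)=\sum_{e\in F}y_e$. Our argument adapts the uncrossing of tight cuts from matching theory [ELP]. Related perturbations of fractional matchings on infinite graphs appear in [BKS].

Suppose (B) holds. Five independent samples $\sigma^1,\dots,\sigma^5$ from $\rho_J$ then give five distinct pairs. By Theorem 1, $\rho_J$ is the periodic metastate. So $\sigma^i$ and $\sigma^j$ differ along a bi-infinite dual path $P_{ij}$. Let $H$ be the union of these paths. It is connected, since $P_{1i}\triangle P_{1j}=P_{ij}$ is connected. All vertex sets and boundaries below refer to $H$.

**Step 1: if $\delta U$ is finite, then $U$ or its complement is finite.** Send each vertex of $H$ to a nearest vertex of $P_{ij}$ in the graph metric of $H$, breaking ties lexicographically. By stationarity and mass transport, every vertex has finitely many preimages.

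If $U$ is infinite, it must therefore contain infinitely many vertices of $P_{ij}$. Otherwise all of $U$ would be sent into a finite set, consisting of $P_{ij}\cap U$ and the nearest points of the endpoints of $\delta U$. If the complement is also infinite, each $P_{ij}$ has one end on each side and crosses $\delta U$ an odd number of times. This contradicts $P_{12}\triangle P_{13}=P_{23}$.

**Tight sets.** Let $\eta^i$ be the set of edges of $H$ with $J_e\sigma^i_e<0$. Since $\eta^i\triangle\eta^j=P_{ij}$, these five sets have the same set $T$ of odd-degree vertices. Put $x=\sum_i1_{\eta^i}$, so $x\ge1$ on $H$.

Call a finite set $U$ *odd* if $|U\cap T|$ is odd. Each $\eta^i$ then crosses $\delta U$ an odd number of times, so $x(\delta U)=5$ or $x(\delta U)\ge7$. In the first case call $U$ *tight*. Each $\eta^i$ crosses the boundary of a tight set exactly once. Tight sets are connected: an odd component already uses the whole boundary, and $H$ is infinite and connected.

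**Step 2: a.s. no nonzero finitely supported $z$ on the edges of $H$ has $z(\delta U)=0$ for all tight $U$.** If such a $z$ exists, a rational one does. Put $w_e=|J_e|$. Almost surely $w\cdot z\ne0$ for every nonzero rational $z$, so we may assume $\|z\|_\infty\le1/4$ and $w\cdot z<0$.

By the ergodic theorem, every large dual box of side $n$ then contains at least $cn^2$ such vectors, with disjoint supports and each with $w\cdot z\le-c$. Here $c>0$ may be random. Let $y=(x+\sum z)/5$. Then $y\ge0$, and $y(\delta U)\ge1$ for every odd $U$. Indeed, tight cuts are unchanged, and for the others $\frac34\cdot7>5$.

Contract the exterior of the box to one vertex and apply the Edmonds–Johnson theorem. We obtain an edge set with the correct parities in the box, whose weight is lower by $c^2n^2/5$ than that of some $\eta^i$ on the edges meeting the box. Close up their symmetric difference using edges of the dual circuit surrounding the box. That circuit has total weight $O(n\log n)$ a.s. The result is a finite spin flip lowering the energy of $\sigma^i$, a contradiction.

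**Step 3: uncrossing.** Two sets *cross* if they intersect and neither contains the other. A family without crossings is *laminar*. Let $\mathcal L$ be a maximal laminar family of tight sets, and assume that each finite set crosses only finitely many members. We claim that if $z(\delta L)=0$ for all $L\in\mathcal L$, then $z(\delta U)=0$ for all tight $U$.

Induct on the number of members that $U$ crosses. If there are none, then $U\in\mathcal L$. If $U$ crosses $L$, then one of the pairs $(U\cap L,\,U\cup L)$ and $(U\setminus L,\,L\setminus U)$ consists of odd sets. Call it $(U',U'')$. Edge by edge,
$$1_{\delta U'}+1_{\delta U''}\le1_{\delta U}+1_{\delta L}.$$
Summing against $x>0$ shows that equality holds and that $U',U''$ are tight. Any member of $\mathcal L$ crossing $U'$ or $U''$ also crosses $U$, while $L$ crosses neither. The claim follows by induction.

**Step 4: a forbidden configuration.** Let $\mathcal L$ be as in Step 3. Consider finitely many disjoint *nodes*, each a member of $\mathcal L$ or a single vertex. Assume that every member of $\mathcal L$ lies in one node, contains all nodes, or avoids all nodes. We claim that the number of edges joining distinct nodes is at most the number of nodes.

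Otherwise there is a nonzero $z$ on these edges with $z(\delta N)=0$ for each node $N$. For a node $N\in\mathcal L$ and $e\in\delta N$, choose $i(e)$ with $\eta^{i(e)}\cap\delta N=\{e\}$. Extend $z$ to the edges inside $N$ as $\sum_{e\in\delta N}z_e1_{\eta^{i(e)}}$. This formula also agrees with $z$ on $\delta N$. So every tight $L\subset N$ has
$$z(\delta L)=\sum_{e\in\delta N}z_e=0.$$
On the boundaries of the other members of $\mathcal L$, $z$ vanishes. This contradicts Steps 2 and 3.

**Step 5: conclusion.** There are two cases.

*Case 1: some nonempty finite set lies in no tight set.* By Poincaré recurrence, there are such sets arbitrarily far away. We first show that each vertex lies in only finitely many tight sets. Otherwise, take a pointwise limit of distinct tight sets containing it. The limit is infinite, because the sets are connected, and it has at most five boundary edges. By Step 1 it is cofinite. Then every sufficiently distant finite set lies in a tight set, a contradiction.

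Choose any maximal laminar family $\mathcal L$. Its maximal members and the uncovered vertices partition $H$ into finite nodes. Contract them. The resulting infinite connected graph has no bridge. Indeed, by Step 1 a bridge would cut off a finite set, whose boundary some $P_{ij}$ would cross exactly once. So the graph contains two distinct cycles, and hence a finite subgraph with more edges than vertices. This contradicts Step 4.

*Case 2: every finite set lies in a tight set.* Call a tight set *full* if it meets all ten paths $P_{ij}$. Each $P_{ij}$ crosses the boundary of a full set. So the five $\eta^i$ use different boundary edges, and the boundary has exactly five edges. By recurrence, there are two disjoint full sets $U_1,U_2$.

Take an increasing sequence of tight sets containing $U_1\cup U_2$ and exhausting $H$. Extend this sequence, together with $U_1,U_2$, to a maximal laminar family $\mathcal L$. The exhausting sequence ensures the finiteness assumption of Step 3.

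Let $U$ be the smallest member containing $U_1\cup U_2$. As nodes, take the maximal members properly contained in $U$ and the remaining vertices of $U$. Say there are $k$ nodes. The sets $U_1,U_2$ lie in different nodes, and both of these nodes are full. Every node has at least two boundary edges, since it meets some $P_{ij}$. Also $|\delta U|=5$. The number of edges joining distinct nodes is therefore at least
$$\tfrac12\big(2(k-2)+5+5-5\big)>k .$$
This contradicts Step 4, and completes the proof of Theorem 3. ∎

## 6. Proof of Corollary 4

Let $(J,\Gamma)$ be any stationary pair with $J\sim\gamma$ and $\Gamma$ a Gibbs measure for $J$. By Theorem 1, $\mathbb E[\Gamma\mid J]=\rho_J$. Under (A), $\alpha_{J,\sigma}(f)=\rho_J(f)$ for $\rho_J$-a.e. $\sigma$. Hence, almost surely,
$$\Gamma(f)=\int\alpha_{J,\sigma}(f)\,\Gamma(d\sigma)=\rho_J(f).$$
Now let $(J,\Gamma_k)$ be pairs with $J\sim\gamma$ whose subsequential limits in law are all of this kind. Approximating $\rho_J(f)$ in $L^1(\gamma)$ by bounded continuous functions gives $\mathbb E|\Gamma_k(f)-\rho_J(f)|\to0$.

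*Part 1.* Apply this to the torus measures. Then apply it to $(J,\Gamma_n^{\tau(J)})$ translated by a uniform point of $\Lambda_n$, where $\tau(J)$ attains the maximum.

*Part 2.* By part 1, the local law of the bond variables of two torus replicas converges to that of two independent samples from $\rho_J$. The torus overlap $R$ is an average of translates of $R_{B_\ell}$. By Jensen's inequality,
$$\limsup_L\mathbb E\langle(R-q)^2\rangle\le\mathbb E\,(\rho_J\otimes\rho_J)\big((R_{B_\ell}-q)^2\big).$$
The right side tends to zero as $\ell\to\infty$, by Theorem 2.

*Part 3.* Center the torus at the origin and put the antiperiodic seam at its boundary. Let $C$ be the parallel layer of $L^{d-1}$ edges through the origin. Flipping the couplings on both $C$ and the seam is a gauge transformation, so $X_L$ is an odd function of $J_C$. The Gaussian Poincaré inequality in $J_C$ and translation invariance along $C$ give
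$$\mathbb EX_L^2\le L^{d-1}\,\mathbb E\big(\langle\sigma_e\rangle_{\rm per}-\langle\sigma_e\rangle_{\rm antiper}\big)^2,$$
where $e\in C$ is the edge at the origin.

By part 1, $\langle\sigma_e\rangle_{\rm per}-m_e(J)\to0$ in $L^2$. Likewise $\langle\sigma_e\rangle_{\rm antiper}-m_e(J')\to0$, where $J'$ is $J$ with the seam flipped. Local approximation gives $m_e(J')-m_e(J)\to0$ in $L^2$. So the right side is $o(L^{d-1})$. ∎
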